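\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf R}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\core}{\mathcal C}
\newcommand{\hull}{\widetilde{\mathcal C}}
\newcommand{\zz}{\mathbf z}
\newcommand{\vir}{\mathrm{vir}}

\title[The genus of quasi-Fuchsian subsurfaces]{The genus of quasi-Fuchsian subsurfaces in a prescribed homology class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

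\begin{abstract}
Liu and Markovic proved that in a closed hyperbolic $3$-manifold, each rational second homology class relative to a link has a multiple represented by a connected quasi-Fuchsian subsurface. We find the asymptotically optimal genus of such subsurfaces. An integral class of Thurston norm $x$ is represented by a connected closed quasi-Fuchsian subsurface of every genus at least $x/2+C$, where $C$ depends only on the manifold. For relative classes we prove a similar statement with a sublinear error. In particular, connected quasi-Fuchsian subsurfaces compute stable commutator length. The norm itself need not be attained, even after passing to multiples.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec-intro}

This paper is about the amount of genus needed to make a homology class quasi-Fuchsian. Throughout, $M$ is an oriented closed hyperbolic $3$-manifold. A \emph{link} $L\subset M$ is a possibly empty finite union of disjoint homotopically nontrivial loops. Liu and Markovic \cite[Theorem 1.3]{LM} showed that every class in $H_2(M,L;\QQ)$ has a positive multiple represented by a connected $\pi_1$-injectively immersed quasi-Fuchsian subsurface. Their theorem gives no control of the genus. We show that, asymptotically, such subsurfaces can be as simple as arbitrary maps of surfaces (Theorem \ref{main}).

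We begin with two special cases.

\begin{corollary}\label{corClosed}
There is a constant $C=C(M)$ with the following property. If $\alpha\in H_2(M;\ZZ)$ has Thurston norm $\|\alpha\|$, then for every integer $g\geq\frac12\|\alpha\|+C$, the class $\alpha$ is represented by a connected closed quasi-Fuchsian subsurface of genus $g$.
\end{corollary}

\begin{corollary}\label{corScl}
Let $\gamma$ be a homotopically nontrivial, rationally null-homologous loop in $M$. The stable commutator length of $\gamma$ is the infimum of $-\chi(F)/2n$ over the connected quasi-Fuchsian subsurfaces $F$ whose boundary covers $\gamma$ positively with total degree $n$.
\end{corollary}

As in \cite{LM}, a compact oriented immersed surface is \emph{quasi-Fuchsian} if it is an essential subsurface of a closed $\pi_1$-injectively immersed quasi-Fuchsian surface. By Gabai's theorem \cite{Gabai}, no connected surface of genus less than $\frac12\|\alpha\|+1$ represents a nonzero class $\alpha$. So Corollary \ref{corClosed} decides which genera occur, up to a bounded number in each class.

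Disconnected quasi-Fuchsian representatives of a closed class come from taut surfaces and, for fibered classes, from the work of Cooper, Long and Reid \cite{CLR}. The issue in Corollary \ref{corClosed} is to connect them at bounded cost. With boundary there is no analogue of taut surfaces to start from. An extremal surface for stable commutator length is $\pi_1$-injective, and Calegari proved that extremal surfaces exist in free groups \cite{CalFree}; see also \cite{CalFaces} for surface groups. A nearly extremal surface, however, need not be $\pi_1$-injective. The construction of \cite{LM} has been refined to control integral classes and boundary geometry \cite{Liu,Sun}, and quasi-Fuchsian subsurfaces with prescribed finite quotients are constructed in \cite{LRS}. What is new here is the genus. Nearly geodesic surfaces alone are not suited to this purpose. If $M$ has no closed totally geodesic surface, they equidistribute as they become flatter (see \cite{AlAssal}), so their genus is much larger than the norm of their class.

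To state the main theorem, let $\chi_-(F)$ be the sum of $\max(-\chi,0)$ over the components of $F$. For $\alpha\in H_2(M,L;\QQ)$ put
$$\|\alpha\|=\inf\,\chi_-(F)/n,$$
where the infimum is over all $n\ge1$ and all maps $(F,\partial F)\to(M,L)$ of compact oriented surfaces that represent $n\alpha$. This is half of the relative Gromov seminorm \cite{Marchand}. For empty $L$ it is the Thurston norm \cite{Gabai}. We call $L$ \emph{independent} if no two of its components have freely homotopic nonzero powers. Knots and unions of distinct primitive closed geodesics are independent. We call $F$ \emph{coherent} if $\partial F$ covers components of $L$, and the degrees over any one component all have the same sign.

\begin{theorem}\label{main}
Let $L\subset M$ be an independent link. For every $\theta>0$ there is a constant $C=C(M,L,\theta)$ with the following property. If $\alpha\in H_2(M,L;\ZZ)$ and $g$ is an integer with
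$$g\,\geq\,\left(\tfrac12+\theta\right)\|\alpha\|+C,$$
then $\alpha$ is represented by a connected coherent quasi-Fuchsian subsurface $(F,\partial F)\looparrowright(M,L)$ of genus $g$ with at most $C$ boundary components. If $L$ is empty, one may take $\theta=0$.
\end{theorem}

The coefficient $\frac12$ is optimal by the definition of the norm. For links that are not independent the statement fails, but the optimal genus is still given asymptotically by a norm, which we identify in Theorem \ref{allLinks}. One might hope to realize the norm exactly after passing to a multiple of $\alpha$. This is impossible in general, and the constant in Corollary \ref{corClosed} cannot be made independent of $M$.

\begin{theorem}\label{sharp}
For every $k$, there are a finite cover $M'$ of $M$ and a class $\alpha\in H_2(M';\ZZ)$ such that, for all $n\geq1$, every connected closed surface representing $n\alpha$ has genus at least $\frac n2\|\alpha\|+k$.
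\end{theorem}

Our main tool is a capping theorem (Theorem \ref{capping}). Given a null-homologous multicurve at infinity of a convex cocompact cover of $M$, subject to a parity condition, it attaches a surface along the multicurve so that the union is again a convex cocompact subgroup. The cost is linear in the length of the multicurve, uniformly over all covers. The caps are built from the panted surfaces of \cite{KM,LM} and from a variant of the hamster wheels of Kahn and Wright \cite{KW}. Sections \ref{Sec-gluing} and \ref{Sec-capping} give the construction.

In Section \ref{Sec-extremal} we use a virtual fibration to find handlebody covers whose convex cores have small boundary compared with their volume. We pull back an arbitrary surface to such a core, cut it off at the boundary, and cap the cut at negligible cost. The new surface factors through a free convex cocompact group, where Calegari's theorem replaces it by a $\pi_1$-injective surface that is no more complicated. In Section \ref{Sec-genus}, a second use of caps connects finitely many such surfaces and proves the results above. Section \ref{Sec-conclusions} records what remains undecided.

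\section{Methodology}\label{Sec-method}

In this section we fix notation and state the two results from which Theorem \ref{main} is assembled. Write $M=\Gamma\backslash\HH^3$. We use the upper half-space model, with $o$ the point at height one above $0$ and $\HH^2$ the plane over $\RR$. The frame bundle is $\SO(M)=\Gamma\backslash\PSL_2(\CC)$. The kernel of $H_1(\SO(M);\ZZ)\to H_1(M;\ZZ)$ is $\{0,\zz\}$, where $\zz$ is the class of a full rotation of a frame. Surfaces are compact and oriented, and a bar over a curve or surface reverses its orientation. Homology relative to a family of loops is taken in the mapping cylinder, so we may homotope $L$ to closed geodesics when convenient.

\subsection{Undistorted surfaces}
A map from a compact complex to $M$ is \emph{undistorted} if on each component it is $\pi_1$-injective with convex cocompact image. We use the following known facts.

\begin{itemize}
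\item[(F1)] Coherent surfaces suffice to compute $\|\alpha\|$. The argument of \cite[Proposition 2.13]{scl}, which cancels boundary components in a finite cover, preserves the homology class.
\item[(F2)] If $\omega$ is a closed $2$-form on $M$, straightening shows that $|\int_F\omega|$ is at most a constant times the sum of $\chi_-(F)$, the length of $\partial F$ and the number of components of $\partial F$.
\item[(F3)] Let $X$ be homotopy equivalent to a finite graph, and let $F\to X$ be a surface with essential boundary components. For some $n\geq1$ there is a componentwise $\pi_1$-injective surface $E\to X$ without closed components, whose boundary covers $\partial F$ positively with degree $n$, such that $\chi_-(E)\leq n\chi_-(F)$. See \cite{CalFree} and \cite[Theorem 4.24, Proposition 2.104]{scl}.
\item[(F4)] The manifold $M$ virtually fibers and has finite covers with $b_1\geq2$. Every convex cocompact subgroup of $\Gamma$ is a retract of a subgroup of finite index \cite{Agol,HW}.
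\item[(F5)] If $F$ is connected and undistorted, with $\chi(F)<0$, then the corresponding cover of $M$, compactified at infinity, is homeomorphic to $F\times[0,1]$ in a way compatible with the marking. When $\partial F\neq\emptyset$, this holds because the cover is a handlebody and every automorphism of its fundamental group is induced by a homeomorphism \cite{McMillan}.
\end{itemize}

\subsection{Curves at infinity}\label{Subsec-infinity}
A \emph{convex cocompact cover} is a manifold $N=H\backslash\HH^3$, where $H<\Gamma$ is nontrivial, convex cocompact and of infinite index. Let $\Omega$ be the domain of discontinuity and $\hull$ the convex hull of the limit set. Put $\core=H\backslash\hull$, $\partial_\infty N=H\backslash\Omega$ and $\widehat N=N\cup\partial_\infty N$. A map to $\widehat N$ determines a homotopy class of maps to $M$.

Let $\pi:\Omega\to\hull$ be the nearest point retraction. A \emph{standard chart} at $\xi\in\Omega$ is an element $g\in\PSL_2(\CC)$ with $g(0)=\xi$ and $g(o)=\pi(\xi)$. It is unique up to rotation. In this chart $\hull$ misses the open unit half-ball, so the unit disc lies in $\Omega$. The point $\pi(z)$ lies outside that half-ball and inside the horoball at $z$ through $o$. Hence
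$$d(\pi(z),o)=O(|z|)\qquad\text{for }|z|\leq\tfrac12 .$$
It follows that the transition to a standard chart at $z$ is $O(|z|)$-close to a rotation. It also follows that a disc whose radius depends only on $M$ embeds in $\partial_\infty N$. We give $\partial_\infty N$ the conformal metric that equals $|dz|$ at the origin of each standard chart. Its local geometry is bounded in terms of $M$ alone.

\begin{definition}
Let $c\subset\partial_\infty N$ be an embedded oriented multicurve, parametrized smoothly by circles of total length $|c|$, and let $\tilde c\subset\Omega$ be its preimage. We call $c$ \emph{$B$-regular} if each circle has length at least $1/B$, and the following hold in a standard chart at any point of $\tilde c$:
\begin{itemize}
\item at the origin, the speed lies in $[1/B,B]$ and the acceleration is at most $B$;
\item each $z\in\tilde c$ with $|z|\leq1/B$ is joined to the origin by an arc of $\tilde c$ of parameter length at most $B|z|$.
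\end{itemize}
\end{definition}

Every smooth embedded multicurve is $B$-regular for some $B\geq2$. The \emph{tangent chart} at a point of $\tilde c$ is the standard chart in which the velocity is positive real. Along a component $c_j$ the tangent charts form a loop $\hat c_j$ in $\SO(M)$. Put
$$\Phi(c)=\sum_j\left([\hat c_j]+\zz\right)\in H_1(\SO(M);\ZZ).$$
If $[c]=0$ in $H_1(M;\ZZ)$, then $\Phi(c)\in\{0,\zz\}$. Two parallel curves with opposite orientations contribute zero. If $H$ is generated by $z\mapsto e^{l}z$, then $\widehat N$ is a solid torus with longitudes $t\mapsto\exp(t(l+2\pi ij))$, $j\in\ZZ$. Replacing $j$ by $j+1$ adds a full rotation about the axis, so it changes $\Phi$ by $\zz$.

Now let $N$ be a finite disjoint union of convex cocompact covers, and let $c\subset\partial_\infty N$ be a nonempty smooth embedded oriented multicurve. A \emph{cap} for $c$ is a connected surface $Y\to M$ with $\partial Y=c$, such that $\widehat N\cup_cY\to M$ is undistorted.

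\begin{theorem}\label{capping}
Suppose that $\Phi(c)=0$.
\begin{enumerate}
\item Every class $\beta\in H_2(M,c;\ZZ)$ with $\partial\beta=[c]$ is represented by caps of all sufficiently large genera.
\item If $c$ is $B$-regular, there is a cap with $-\chi(Y)\leq K|c|$, where $K$ depends only on $M$ and $B$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{closing}
A connected undistorted surface $(F,\partial F)\to(M,L)$ with $\chi(F)<0$, whose boundary covers components of $L$, is homotopic to a quasi-Fuchsian subsurface.
\end{corollary}

\begin{proof}
The closed case follows from (F5). Otherwise let $\widehat N$ be two copies of $F\times[0,1]$, and let $c$ be the two copies of $\partial F\times\{1\}$. Then $\Phi(c)=0$. If $Y$ is a cap, then $\widehat N\cup Y$ is homotopy equivalent to a closed surface that contains $F$. This surface is undistorted, hence quasi-Fuchsian. It embeds in its own cover of $M$, so it is homotopic to an immersion. Homotopic immersed curves in a $3$-manifold are regularly homotopic. By Smale--Hirsch theory, a regular homotopy of the surface therefore carries $\partial F$ onto $L$.
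\end{proof}

\subsection{Nearly extremal surfaces}
The second result ignores connectedness and integrality.

\begin{theorem}\label{extremal}
Let $L$ be independent, $\alpha\in H_2(M,L;\QQ)$ and $\theta>0$. Some multiple $n\alpha$ is represented by a coherent undistorted surface $E$, all of whose components have negative Euler characteristic, such that
$$-\chi(E)\leq n(\|\alpha\|+\theta).$$
\end{theorem}

\section{Gluing with prescribed feet}\label{Sec-gluing}

In this section we put the panted surfaces of \cite{LM} into the form needed for caps. The statements are close to known ones. Surfaces with prescribed feet and wide collars appear in \cite[Theorem 3.11]{Sun}, and Lemma \ref{flat} is a variant of the distortion estimate in the appendix of \cite{KW}.

An \emph{$(R,\epsilon)$-curve} is an oriented closed geodesic with complex length within $\epsilon$ of $R$. A pair of \emph{$(R,\epsilon)$-pants} has complex half lengths within $\epsilon/2$ of $R/2$. A \emph{panted surface} is a surface glued from such pants. We always take $\epsilon$ small in terms of $M$, and $R$ large in terms of $M$ and $\epsilon$. There are finitely many such curves and pants. Cuffs are regarded as parametrized circles, so non-primitive curves need no special treatment.

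The two feet of a pair of pants on a cuff $\gamma$ give one point of a flat torus $\mathcal N_\gamma$, the unit normal bundle modulo translation by the half length. There is an isometry $\sigma:\mathcal N_\gamma\to\mathcal N_{\bar\gamma}$ such that, when cuffs with feet $x$ and $y$ are glued, the complex shear $s$ satisfies $|s-1|=d(\sigma x,y)$. A panted surface is \emph{well glued} if $|s-1|<10\epsilon/R$ at every interior cuff. Its \emph{model} is the hyperbolic structure in which all cuffs have length $R$ and all shears equal $1$. For an $(R,\epsilon)$-multicurve $\eta$, define $\Phi(\eta)$ as in Subsection \ref{Subsec-infinity}, using the nearly closed loops of parallel frames along its components. This is the invariant $\Phi$ of \cite{LM}. We quote three results.

\begin{itemize}
\item[(P1)] If $\Phi(\eta)=0$, every $\beta\in H_2(M,\eta;\ZZ)$ with $\partial\beta=[\eta]$ is represented by a connected panted surface bounded by $\eta$ \cite[Theorem 1.4]{LM}.
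\item[(P2)] There is a connected closed null-homologous panted surface $Q$ whose cuffs are nonseparating and satisfy $|s-1|\leq2\epsilon/R$, and whose feet are $\epsilon/R$-dense in $\mathcal N_\gamma$ for every $(R,\epsilon)$-curve $\gamma$ \cite[Theorem 2.10(2), Lemmas 3.3--3.9]{LM}.
\item[(P3)] A connected closed well glued surface is $\pi_1$-injective and quasi-Fuchsian. The boundary map from its model extends to a $(1+O(\epsilon))$-quasiconformal map of the sphere \cite[Theorems 1.3 and 2.1]{KM}.
\end{itemize}

\subsection{Adapted surfaces}
Let $\eta$ be a nonempty $(R,\epsilon)$-multicurve with a unit normal vector prescribed on each component. A connected well glued surface $W$ bounded by $\eta$ is \emph{adapted} if each prescribed vector is within $2\epsilon/R$ of a foot, and every essential arc of the model with endpoints on the boundary has length at least $R/4$.

\begin{proposition}\label{adapted}
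Suppose that $\Phi(\eta)=0$. Every class $\beta\in H_2(M,\eta;\ZZ)$ with $\partial\beta=[\eta]$ is represented by adapted surfaces of all sufficiently large genera. Moreover, there is an adapted surface with $-\chi(W)$ at most $K(M,R,\epsilon)$ times the number of components of $\eta$.
\end{proposition}

\begin{proof}
We first explain how to \emph{repair} an interior cuff $\gamma$ with feet $x$ and $y$, using a form of the hybriding of \cite{LM}. Choose feet $x_1,\dots,x_k\in\mathcal N_\gamma$ of $Q$ so that consecutive terms of $x,x_1,\dots,x_k,\sigma^{-1}y$ are within $3\epsilon/R$. Here $k$ is bounded in terms of $M,R,\epsilon$. Cut $k$ copies of $Q$ along the corresponding cuffs, and insert them in series at $\gamma$. All the new cuffs are well glued. Connectedness and the homology class are preserved, and the genus grows by $k(g(Q)-1)$. Repeating a term lets us increase $k$ at will.

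Next we add collars. For each component $\gamma$ of $\eta$, take a pair of pants from $Q$ with a foot near the prescribed vector. Attach further pants from $Q$, well glued, to form a binary tree of depth at least $Re^{R/4}$. Double the tree along its outer cuffs. The double is bounded by $\gamma\sqcup\bar\gamma$ and is homologous to an annulus. Given a connected panted surface $W_0$ bounded by $\eta$, attach these doubles along the curves $\bar\gamma$, and repair every interior cuff that is not already well glued. In a model pair of pants, distinct cuffs are at least $e^{-R/4}$ apart, and an essential arc from a cuff to itself has length at least $R/2$. A geodesic arc from the boundary to the boundary either crosses a whole tree or turns back inside a pair of pants. So the result is adapted.

For the first assertion, take $W_0$ from (P1). Before adding collars, attach in series at one boundary curve $j$ copies of a pair of pants doubled along two of its cuffs. This raises the genus by $j$ and keeps the class. Letting $j$ vary, we reach every residue of the genus modulo $g(Q)-1$. Lengthening one repair then gives all large genera.

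For the second assertion, note that the multicurves with $\Phi=0$ form a finitely generated monoid, by Gordan's lemma. So $\eta$ bounds a disjoint union of surfaces taken from a finite list. For each pair $\gamma,\gamma'$, use (P1) to fix a connected panted surface bounded by $\gamma\sqcup\bar\gamma\sqcup\gamma'\sqcup\bar\gamma'$. Attaching it along $\bar\gamma\sqcup\bar\gamma'$ joins two components at bounded cost. We obtain a connected $W_0$ of linear size. Collars and repairs multiply the size by a bounded factor.
\end{proof}

\subsection{Comparison with the model}
Two isometries of $\HH^3$ are \emph{$\tau$-close at $y$} if they differ by at most $\tau$ on the unit ball about $y$. Let $Y$ be a hyperbolic surface with boundary, with universal cover $\widetilde Y\subset\HH^2$, and let $Y\to M$ induce $\phi:\pi_1(Y)\to\Gamma$. A \emph{$\tau$-flattening} is a family $g_y\in\PSL_2(\CC)$, $y\in\widetilde Y$, such that
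$$g_{\gamma y}=\phi(\gamma)g_y\gamma^{-1}\qquad(\gamma\in\pi_1(Y)),$$
and such that $g_y$ and $g_{y'}$ are $\tau$-close at $y$ whenever $d(y,y')\leq1$. If $y,y'$ are joined in $\widetilde Y$ by a path of length at most $\rho$, then $g_y$ and $g_{y'}$ are $O_\rho(\tau)$-close at $y'$. In particular,
\begin{equation}\label{nearIsometry}
|d(g_yy,g_{y'}y')-d_{\HH^2}(y,y')|=O_\rho(\tau).
\end{equation}

\begin{lemma}\label{flat}
Given $\tau>0$, the following holds for small $\epsilon$ and large $R$. A connected well glued surface $W$ is $\pi_1$-injective, and its model has a $\tau$-flattening with this property. Let $\tilde\eta$ be a lift of a boundary curve of the model, and $v$ a foot on it. Let $g$ be the isometry carrying $(\tilde\eta,v)$ to the corresponding oriented geodesic and foot in $\HH^3$. Then $g_y$ and $g$ are $\tau$-close at $y$, for every $y\in\tilde\eta$ within distance $R$ of $v$.
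\end{lemma}

\begin{proof}
Doubling $W$ and repairing the cuffs embeds it in a closed well glued surface. Let $h$ be the map given by (P3). By compactness of normalized quasiconformal maps, we can choose $g_y$ equivariantly so that $g_y^{-1}h$ is $o(1)$-close to the identity on $\partial\HH^2$, in the visual metric from $y$, as $\epsilon\to0$. This is an $o(1)$-flattening.

Normalize so that $g$ is the identity, $\tilde\eta$ joins $0$ to $\infty$, and $v$ is based at $o$ and points towards $1$. Follow the seam at $v$ to the next cuff, shear along that cuff, follow the next seam, and so on. Put $m_t(z)=(z+t)/(1+tz)$. After conjugating by $z\mapsto1/z$ if necessary, the $k$-th cuff has the endpoint $\zeta_1$ given by
$$\zeta_k=t_k,\qquad \zeta_j=m_{t_j}(e^{s_j}\zeta_{j+1})\quad(1\leq j<k).$$
Here $s_j=1+O(\epsilon/R)$ are the shears, and $t_j=\tanh(d_j/2)$, where $d_j$ are the complex lengths of the seams. Denote model values by a superscript $0$. The hexagon formula gives $t^0\sim e^{-R/4}$ and $t_j=t^0(1+O(\epsilon))$.

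Let $k\leq R/2-5$. Induction gives $\zeta^0_j\leq2t^0e^{k-j}$, so $\sum_jt^0\zeta^0_{j+1}<1/10$. Consequently $\zeta^0_1$ is comparable to $e^{k-R/4}$. Put $D_j=|\zeta_j/\zeta_j^0-1|$. The ratio of the numerators of $\zeta_j$ and $\zeta_j^0$ is a convex combination of $e^{s_j-1}\zeta_{j+1}/\zeta^0_{j+1}$ and $t_j/t^0$. Estimating the denominators as well, we find, as long as $D_{j+1}\leq1$,
$$D_j\leq\max\{D_{j+1}+O(\epsilon/R),\,O(\epsilon)\}+O\big(t^0\zeta^0_{j+1}(D_{j+1}+\epsilon)\big).$$
Since $D_k=O(\epsilon)$ and $k\leq R$, Gronwall's inequality yields $D_1=O(\epsilon)$. Thus $h(\zeta_1^0)=\zeta_1=\zeta_1^0(1+O(\epsilon))$.

The neighbouring feet on $\tilde\eta$ are obtained by dilating by $e^{\pm R/2}$ in the model, and by $e^{\pm R/2+O(\epsilon)}$ in $\HH^3$. Repeat the argument at the feet within distance $2R$ of $v$. For every $r\in[e^{-R},e^R]$ we get a positive number $z$, comparable to $r$, with $h(z)=z(1+O(\epsilon))$. As $h$ also fixes $0$ and $\infty$, the isometry $g_y$ is $o(1)$-close to the identity at the point $y$ of height $r$ on $\tilde\eta$.
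\end{proof}

\section{Capping curves at infinity}\label{Sec-capping}

In this section we prove Theorem \ref{capping}. Seen from far outside the convex core, a regular curve looks like a horocycle. We attach to it a wheel that converts it into $(R,\epsilon)$-curves, and we fill these by an adapted surface. Suppose that $c$ is $B$-regular and, as we may, that it meets every component of $N$. The constants below depend only on $M$ and $B$. They are chosen in the order
$$A,\quad\rho,\quad\tau,\quad\epsilon,\quad\delta,\quad k,\quad R,$$
where $\tau,\epsilon,\delta$ are small and the others are large. The first two are specified in Subsection \ref{Subsec-undistorted}.

\subsection{Marked points}
Divide each component of $c$ into $m$ steps of equal parameter length $r\in[1/k,2/k]$, with $m\equiv6\pmod{12}$. Let $\xi_i$ be the division points on $\tilde c$, with tangent charts $g_i$ and speeds $v_i$. Put
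$$f_i(z)=g_i(rv_iz),\qquad p_i=f_i(o),\qquad u(z)=z+1.$$
We call the $p_i$ \emph{marked points}. Let $V$ be the closed $\log(Bk)$-neighbourhood of $\hull$.

\begin{lemma}\label{marked}
Given $\delta,\rho_1>0$, the following hold for all $k$ that are large in terms of $B,\delta,\rho_1$.
\begin{enumerate}
\item For consecutive points, $f_i^{-1}f_{i+1}$ is $\delta$-close to $u$ at $o$.
\item We have $p_i\in V$. Every point of $f_i^{-1}V$ within distance $\rho_1$ of $o$ has height at least $1/(3B^2)$.
\item If $d(p_i,p_j)\leq\rho_1$, then $\xi_i$ and $\xi_j$ are $O_{B,\rho_1}(1)$ steps apart along $\tilde c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\psi=g_i^{-1}g_{i+1}$ is $O_B(r)$-close to the identity. Also $\psi(0)=rv_i+O_B(r^2)$ and $v_{i+1}=v_i+O_B(r)$. Since $f_i^{-1}f_{i+1}(z)=\psi(rv_{i+1}z)/(rv_i)$, this proves (1).

The distance from $p_i$ to $\hull$ is $-\log(rv_i)\leq\log(Bk)$. The set $f_i^{-1}\hull$ misses the open half-ball of radius $1/(rv_i)$. As $k\to\infty$, the $\log(Bk)$-neighbourhood of the exterior of this half-ball approaches the horoball above height $1/(rv_iBk)\geq1/(2B^2)$. This proves (2).

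For (3), work in the chart $g_i$. The point $\pi(\xi_j)$ is within $\rho_1$ of $o$. The ray from it to $\xi_j$ passes within $\rho_1$ of the point at height $rv_i$ above $0$. Hence $|\xi_j|=O_{\rho_1}(rv_i)$, and regularity applies.
\end{proof}

\subsection{Wheels}
Define $T$ by $e^{T/2}=2\cosh(R/6)$, and put $w(z)=-e^{-T}/z$. The group $\langle u,w\rangle$ is a Fuchsian group isomorphic to $\ZZ*\ZZ_2$. Its convex core has a cusp, a cone point, and a boundary geodesic of length $R/3$, which corresponds to $uw$. Truncate the cusp at height one.

Since $m\equiv6\pmod{12}$, some closed oriented surface has a one-vertex triangulation with $m/2$ edges. This gives a free involution $i\mapsto i^*$ of $\ZZ_m$ for which all cycles of $i\mapsto(i+1)^*$ have length three. The \emph{wheel} is the $m$-fold cover of the truncated core on which $u$ and $w$ act by $i\mapsto i+1$ and $i\mapsto i^*$. It is a hyperbolic surface with one horocyclic boundary component, carrying $m$ points at unit spacing, and $m/3$ geodesic boundary components of length $R$. The $m$ points are joined in pairs by geodesic \emph{spokes} of length $T>R/3$. They carry frames $f_i^0$ with $f^0_{i+1}=f_i^0u$ and $f^0_{i^*}=f^0_iw$.

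Two features are visible in the fundamental strip $0\leq\operatorname{Re}z\leq1$. Every point of the wheel is within distance $2$ of a spoke. Two distinct lifted spokes come within a bounded distance of each other only near a common horocycle, on which their ends are boundedly many steps apart.

We map one wheel to $M$ for each component of $c$, orienting it so that its horocycle runs along $c$. The unit horocyclic arcs go to the segments $[p_i,p_{i+1}]$. The frame flow is mixing (see \cite[Lemma 4.15]{LM}). So for large $R$ there are $e,e'\in\PSL_2(\CC)$, $\delta$-close to the identity at $o$, with
$$\Gamma f_i\,e\,w\,e'=\Gamma f_{i^*}.$$
Send the spoke to the segment from $f_ie(o)$ to $f_iew(o)$, with its ends moved to the marked points. The wheel deformation retracts to its horocycle and spokes, so this determines the map up to homotopy.

In the universal cover, assign to a spoke the isometry $f_ie(f_i^0)^{-1}$. At either end $j$ of the spoke, this is $O(\delta)$-close to $f_j(f_j^0)^{-1}$. Let $g_y$ be the isometry of a spoke nearest to $y$, chosen equivariantly. By Lemma \ref{marked}(1) and the two features above, this is an $O(\delta)$-flattening.

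Each geodesic boundary component consists of three arcs of length $R/3$, each of which follows a spoke. The isometries of these spokes carry its tangent frames to a closed $O(\delta)$-pseudo-orbit of the frame flow with three jumps. By the closing lemma (compare \cite[Lemma 4.8]{LM}), the pseudo-orbit is $O(\delta)$-shadowed by a closed geodesic of complex length $R+O(\delta)$. Thus there is an isometry $g$ that takes a lift of the boundary component to the corresponding lift of this geodesic, and is $O(\delta)$-close to $g_y$ at every point $y$ of a fundamental segment. For $\delta$ much smaller than $\epsilon$, the geodesic boundaries of the wheels give an $(R,\epsilon)$-multicurve $\eta$.

\begin{lemma}
We have $\Phi(\eta)=-\Phi(c)$.
\end{lemma}

\begin{proof}
Apply $g_y$ to the frames of a wheel at $y$. After a small perturbation this gives a continuous map from the unit tangent bundle of the wheel to $\SO(M)$. It sends a fibre to $\zz$, the tangent lift of the horocycle to $[\hat c_j]$, and the tangent lifts of the other boundary curves to their loops of parallel frames. By the Poincar\'e--Hopf theorem, the tangent lifts of all boundary curves add up to $\pm\chi$ times the fibre. Finally, $\chi$ has the parity of the number of boundary curves.
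\end{proof}

Hence $\Phi(\bar\eta)=0$. On each component of $\bar\eta$, prescribe the image under $g$ of the outward normal of the wheel at the start of the fundamental segment. Let $W$ be an adapted surface bounded by $\bar\eta$. Glue its model to the wheels, matching each of these normals with the corresponding foot, and glue the maps to $M$ accordingly. Call the result $Y$. Along each component of $\eta$, the isometry $g$ just found agrees up to $O(\epsilon/R)$ with the isometry $g$ of Lemma \ref{flat}. So the flattenings of the pieces combine to a $\tau$-flattening of $Y$.

The surface $Y$ is connected, and $\widetilde Y$ is the complement in $\HH^2$ of horoballs that are pairwise at least $R/4$ apart. The wheels have at most $k|c|$ marked points in all. By Proposition \ref{adapted}, we can arrange the class and genus of $Y$ as in Theorem \ref{capping}(1), or its size as in Theorem \ref{capping}(2). It remains to show that $Y$ is a cap.

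\subsection{Proof of Theorem \ref{capping}}\label{Subsec-undistorted}
Let $X'$ be the union of $Y$ and the quotients $H\backslash V$, glued at the marked points, with its length metric. Form $X$ by attaching a bigon between each unit horocyclic arc and the corresponding segment $[p_i,p_{i+1}]$. Then $X$ is homotopy equivalent to $\widehat N\cup_cY$ over $M$. Let $\widetilde X'$ be the preimage of $X'$ in the universal cover of $X$. It is a proper geodesic space on which $\pi_1(X)$ acts properly and cocompactly.

Define an equivariant map $f:\widetilde X'\to\HH^3$ that is isometric on each copy of $V$, and is $y\mapsto g_yy$ elsewhere. By Lemma \ref{marked}, distinct marked points are at least $1/2$ apart. So $d(fx,fy)\leq2d(x,y)+2$ for small $\tau$.

\begin{lemma}\label{local}
There is $A=A(B)$ such that, for any $\rho$ and a suitable choice of the later constants,
$$d(x,y)\leq d(fx,fy)+A\qquad\text{whenever }d(x,y)\leq\rho .$$
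\end{lemma}

\begin{proof}
We take $\tau$ so small that the errors in \eqref{nearIsometry} are less than $1$ on all the scales below, which are bounded in terms of $B$ and $\rho$.

Consider a geodesic from $x$ to $y$. Since $\rho<R/4$, any subarc in $Y$ between marked points is homotopic into a horocycle, and hence across bigons into $H\backslash V$. So all marked points on the geodesic lie in one copy of $V$. By Lemma \ref{marked}(3), the first and last of them are joined by a horocyclic path of length $O_{B,\rho}(1)$. If $x$ and $y$ both lie in one copy of $V$, the claim is clear by convexity. Up to symmetry, two cases remain.

\emph{Case 1: $x$ and $y$ are joined by a path in $Y$ of length $O_{B,\rho}(1)$.} Lift the path to $\widetilde Y$. The segment $[x,y]\subset\HH^2$ meets at most one horoball. Replace the part inside the horoball by horocyclic arcs to the nearest marked points, joined by a geodesic in $V$. By \eqref{nearIsometry}, the new path in $\widetilde X'$ has length at most $d_{\HH^2}(x,y)+3\leq d(fx,fy)+4$.

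\emph{Case 2: $y$ lies in a copy of $V$, and $x$ is joined to a marked point of that copy by a path in $Y$ of length at most $\rho$.} There is a marked point $p_i$ on the same horocycle such that $(f_i^0)^{-1}x$ lies at height $e^{-s}\leq1$ above a point of $[-\frac12,\frac12]$. Then
$$d(x,y)\leq s+\tfrac12+d(p_i,fy).$$
The point $f_i^{-1}fx$ is within distance $1$ of $(f_i^0)^{-1}x$. By Lemma \ref{marked}(2), the point $f_i^{-1}fy$ has height at least $1/(3B^2)$. The distance formula in the upper half-space now gives
$$d(fx,fy)\geq s+d(p_i,fy)-O_B(1).\qedhere$$
\end{proof}

Choose $\rho$, in terms of $A$, by the local-to-global principle for quasi-geodesics \cite[Chapter 3]{CDP}. Then $f$ is a quasi-isometric embedding with constants depending only on $A$. An element of the kernel of $\pi_1(X)\to\Gamma$ therefore moves every point of $\widetilde X'$ by $O_A(1)$. Take a base point in $W$ at distance $R/8$ from $\partial W$. For large $R$ the element is represented by a loop in $W$, so it is trivial by Lemma \ref{flat}. Thus $X\to M$ is $\pi_1$-injective, and its image is convex cocompact because $f$ is a quasi-isometric embedding. This proves Theorem \ref{capping}.\qed

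\section{Nearly extremal surfaces}\label{Sec-extremal}

In this section we prove Theorem \ref{extremal}. The closed case is a consequence of known results, and we treat it first.

\subsection{Closed classes}

\begin{lemma}\label{closedBlocks}
There are finitely many connected closed quasi-Fuchsian surfaces $Q_i\to M$ such that every $\alpha\in H_2(M;\QQ)$ can be written as $\sum s_i[Q_i]$, with rational $s_i\geq0$ and $\sum s_i|\chi(Q_i)|\leq\|\alpha\|$.
\end{lemma}

\begin{proof}
Take a cover $M'\to M$ of finite degree $d$ with $b_1(M')\geq2$. The Thurston unit ball of $M'$ is a rational polytope, and its vertices are not fibered classes \cite{Thurston}. Represent a multiple of each vertex by an embedded norm-minimizing surface without null-homologous components, and let $Q_i$ be one of its components. Since a vertex is an extreme point, $Q_i$ is norm-minimizing in a positive multiple of the vertex. It is incompressible, nonseparating and not a fibre, so it is quasi-Fuchsian by the theorem of Bonahon and Thurston \cite{Bonahon}. The transfer of $\alpha$ to $M'$ has norm at most $d\|\alpha\|$. Write it as a nonnegative combination of the vertices of one face, push forward, and divide by $d$.
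\end{proof}

\subsection{Handlebodies with small boundary}

\begin{lemma}\label{folner}
There are convex cocompact covers $N_b$, $b=1,2,\dots$, with free fundamental groups, whose convex cores $\core_b$ satisfy the following. The boundary $\partial\core_b$ is covered by $O(b)$ unit balls, and $\operatorname{vol}(\core_b)/b\to\infty$.
\end{lemma}

\begin{proof}
By (F4), $\Gamma$ has a finite index subgroup $\Sigma\rtimes\langle t\rangle$, where $\Sigma$ is a closed surface group. Write $\Sigma=\Sigma_0\rtimes\langle s\rangle$, and choose $a_1,\dots,a_q\in\Sigma_0$ that generate $\Sigma$ together with $s$. Let $H_b$ be generated by the elements $s^ja_is^{-j}$ with $|j|\leq b$. This group is free, and it is convex cocompact by \cite{SS}. Put $N_b=H_b\backslash\HH^3$.

The union of the $H_b$ is $\Sigma_0$. It is subnormal in a lattice, so its limit set is the whole sphere. Hence the hulls $\hull_b$ exhaust $\HH^3$. Let $\mu>0$ be less than $1$, the injectivity radius of $M$ and the Margulis constant. Given $k$, choose $b_0$ so that $\hull_{b_0}$ contains the $\mu$-balls about $t^io$ for $0\leq i<k$. Then $\hull_b$ contains the $\mu$-balls about $s^jt^io$ for $|j|\leq b-b_0$. The cosets $H_bs^jt^i$ are distinct, so these balls embed disjointly in $\core_b$. As $k$ is arbitrary, $\operatorname{vol}(\core_b)/b\to\infty$.

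For large $b$, the core is a handlebody of genus $O(b)$. Its boundary is intrinsically a hyperbolic surface \cite{EM}, so the $\mu/2$-thick part of the boundary is covered by $O(b)$ unit balls. Consider a path of $2b$ edges labelled $s$, with loops labelled $a_1,\dots,a_q$ at every vertex. This connected graph maps $\pi_1$-surjectively to $N_b$ with length $O(b)$. Retract it into $\core_b$. A point $x$ in the thin part of $\partial\core_b$ lies on an essential simple loop of length less than $\mu$. By Dehn's lemma, this loop bounds a disc in the intersection of $\core_b$ with the $\mu$-ball about $x$. The graph meets the disc, since otherwise it would be carried by a proper free factor. So the thin part also lies in $O(b)$ unit balls.
\end{proof}

\subsection{Untangling}

\begin{lemma}\label{untangle}
For every $K$ there is $B=B(M,K)$ with the following property. Let $N$ be a convex cocompact cover, and let $c_1$ be a family of oriented loops in $\partial_\infty N$. Suppose that $c_1$ is divided into $b$ arcs of length at most $K$, of which at most $K$ meet any unit disc. Then there are a $B$-regular multicurve $c$ with $|c|\leq Bb$, and a surface mapped to $\partial_\infty N$ with boundary $c\sqcup\bar c_1$ and $\chi_-\leq Bb$.
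\end{lemma}

\begin{proof}
All bounds here depend only on $M$ and $K$. Smooth the metric by a partition of unity in standard charts. This gives a comparable metric with bounded derivatives and with injectivity radius bounded below. The Delaunay triangulation of a sufficiently fine maximal separated set has edge lengths and angles bounded above and below. Homotope each arc of $c_1$ to an edge path of bounded length, and fill any constant loop by a disc. Each edge is then traversed a bounded number of times.

Thicken the $1$-skeleton into discs and bands of definite size, and separate the strands in each band into evenly spaced parallel arcs. At each vertex disc, equally many strands enter and leave. Reconnect them by disjoint oriented arcs, which is possible by repeatedly joining an adjacent entering and leaving pair. Only finitely many patterns occur. Drawing each of them by a fixed smooth model gives a $B$-regular multicurve $c$. At each of the $O(b)$ vertices involved, the new pairing differs from the old one by boundedly many transpositions. Each transposition is realized by attaching one band, and this gives the required surface.
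\end{proof}

\subsection{Proof of Theorem \ref{extremal}}
We may replace the components of $L$ by the underlying primitive closed geodesics $\ell_j$, which are distinct by independence. Indeed, this does not change rational homology or increase the norm. Also, a surface with negative Euler characteristic has finite covers in which all boundary degrees are divisible by any given integer.

By (F1), after scaling $\alpha$ it is enough to start with a coherent surface $F$ that represents $\alpha$ and has no sphere component, and to achieve a ratio $-\chi(E)/n$ arbitrarily close to $\chi_-(F)$. If $F$ is closed, Lemma \ref{closedBlocks} applies. Otherwise, discard the components of $L$ not covered by $\partial F$, and orient the rest so that $\partial\alpha=\sum a_j[\ell_j]$ with integers $a_j>0$.

Fix a trivalent cell structure on $F$, and make the map piecewise smooth. Take $N=N_b=H\backslash\HH^3$ from Lemma \ref{folner}. Let $V$ be the closed $1$-neighbourhood of its core, and put $D=\operatorname{vol}(V)/\operatorname{vol}(M)$. Then $D/b\to\infty$. From now on, implied constants may depend on $M$, $L$ and $F$, but not on $b$. Every point of $M$ has $D+O(b)$ preimages in $V$, and $O(b)$ preimages within any fixed distance of $\partial V$.

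\medskip\noindent\textbf{Step 1: closing the lifts of $L$.}
The closed lifts of $L$ in $N$ lie in the core. The other lifts are proper lines. Of these, $O(b)$ meet $V$, each in a compact interval, and each leaves $V$ along two rays.

Lift these rays to $\HH^3$. The hyperbolic sine of the distance to a plane solves $y''=y$ along geodesics. Applied to a support plane of $\hull$, this shows that each ray $\varrho$ satisfies $d(\varrho(t),\hull)\geq t$. Let $U(\varrho,T)$ be the half-space beyond the plane orthogonal to $\varrho$ at time $T$. For large $T$ it has distance $T+O(1)$ from $\hull$, and its nearest point projection to $\hull$ lies within a universal distance of $\varrho(0)$.

We claim that for a fixed large $T$, independent of $b$, these half-spaces are pairwise disjoint. For rays that start far apart, this follows from the projections. For rays that start within a bounded distance, only finitely many configurations of lifts of $L$ occur modulo $\Gamma$. Distinct lifts have no common endpoint, so the claim follows. A geodesic crosses a plane at most once, so no ray enters the half-space of another.

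For the two rays of a line over $\ell_j$, choose times in $[T+1,\,T+1+\operatorname{length}(\ell_j)]$ so that the distance between the two planes is a multiple of $\operatorname{length}(\ell_j)$. Remove the two half-spaces beyond them from $N$, and glue the planes by the corresponding power of the element of $\Gamma$ that translates along the line. Do this for every line that meets $V$. By the Klein--Maskit combination theorem \cite{Maskit}, the result is a convex cocompact cover $N'$ whose group is the free product of $H$ with a free group. Each of the lines has become a closed lift of $L$.

The surface $\partial_\infty N'$ is obtained from $\partial_\infty N$ by removing discs and gluing their boundary circles. In standard charts of $N$, the discs have size bounded above and below. The slabs $U(\varrho,T)\setminus U(\varrho,T+1)$ give the glued circles collars of definite width. So each remaining point is the centre of a disc of definite radius that misses the new limit set. The new hull contains the old one, and therefore the metrics of $\partial_\infty N$ and $\partial_\infty N'$ are uniformly comparable on their common part.

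\medskip\noindent\textbf{Step 2: cutting the surface.}
Pull $F$ back to $N$. Let $F_1$ be the union of the closed $2$-cells whose images meet $V$. It is a compact surface, and it maps to $N'$ if $T$ was chosen large enough. Every cell of $F$ has $D+O(b)$ lifts in $F_1$. All but $O(b)$ components of $F_1$ are finite covers of components of $F$. Thus
\begin{equation}\label{cut}
\chi_-(F_1)\leq D\chi_-(F)+O(b),\qquad\int_{F_1}\omega=D\int_F\omega+O(b)
\end{equation}
for each fixed $2$-form $\omega$.

A boundary line of the pullback that meets the preimage of $V$ does so in an arc $I\subset\partial F_1$. Let $J$ be the rest of the corresponding closed lift in $N'$. Attach to $F_1$, at the ends of $I$, a band that runs along $J$. After these $O(b)$ attachments, the boundary has two parts. One part covers closed lifts of $L$ positively, with total degree $d_j=Da_j+O(b)$ over $\ell_j$. The other part, $c_0$, consists of $O(b)$ arcs of bounded length. These arcs lie outside the interior of $V$ and within bounded distance of $V$. Boundedly many of them meet any unit ball, since they are lifts of finitely many paths in $M$, each lift being used boundedly often.

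\medskip\noindent\textbf{Step 3: capping the cut.}
Cut $c_0$ at the glued planes, and project the pieces to $\partial_\infty N$ along normal rays from the core. This projection is uniformly Lipschitz outside $V$. Extend the pieces by arcs of bounded length so that their ends match on the glued circles. Reroute each passage through a removed disc along its boundary circle, which multiplies length by a bounded factor. The removed half-spaces are contractible, so the resulting family $c_1\subset\partial_\infty N'$ is homotopic to $c_0$ in $\widehat{N'}$. It satisfies the hypothesis of Lemma \ref{untangle}, with $O(b)$ arcs and a constant independent of $b$. Attaching the homotopy and the surface given by that lemma, we replace $c_0$ by a uniformly regular multicurve $c$ with $|c|=O(b)$.

In $H_1(M;\ZZ)$ we have $[c]=-\sum d_j[\ell_j]$ and $\sum a_j[\ell_j]=0$. Choose an integer $D'=D+O(b)$ such that every $e_j=D'a_j-d_j$ is positive. For each $j$, add to $N'$ a disjoint union of $e_j$ copies of the cyclic cover corresponding to $\ell_j$. In each copy, add to our surface an annulus bounded by the core and a reversed longitude at infinity. Let $c^+$ be the union of $c$ and these reversed longitudes. Then $[c^+]=0$ in $H_1(M;\ZZ)$. After changing one longitude if necessary, $\Phi(c^+)=0$. The longitudes come from a finite list, so $c^+$ is uniformly regular.

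Theorem \ref{capping}(2) gives a cap $Y$ with $-\chi(Y)=O(b)$. Let $X$ be the union of $Y$ and the compactified covers. Attaching $\bar Y$ to our surface, we get a surface $F_2\to X$ whose boundary covers $L$ positively and represents $D'\partial\alpha$. By \eqref{cut},
$$\chi_-(F_2)\leq D\chi_-(F)+O(b).$$
The class $\beta=[F_2]-D'\alpha$ lies in $H_2(M;\ZZ)$. Apply (F2) to the part of $F_2$ outside $F_1$ and the bands. Together with \eqref{cut}, this shows that every fixed closed $2$-form has integral $O(b)$ over $\beta$. Hence $\|\beta\|=O(b)$.

\medskip\noindent\textbf{Step 4: passing to an extremal surface.}
Collapse one of the added solid tori onto its longitude. This makes a boundary circle of $Y$ free. Since $Y$ is connected, it then collapses onto a graph that contains its other boundary circles. All the covers are handlebodies, so $X$ is homotopy equivalent to a graph.

Apply (F3) to $F_2\to X$, obtaining $E\to X$ and $n$. As $H_2(X)=0$, we have $[E]=n[F_2]$ in $H_2(M,L;\ZZ)$. The map $X\to M$ is undistorted, and finitely generated subgroups of free groups are quasiconvex. So $E$ is undistorted. It is coherent, and by independence no component is an annulus. After replacing $E$ by several copies of itself, Lemma \ref{closedBlocks} provides a closed undistorted surface that represents $-n\beta$ with $\chi_-=nO(b)$. Its union with $E$ represents $nD'\alpha$, and the ratio of $-\chi$ to $nD'$ is at most
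$$\frac{D\chi_-(F)+O(b)}{D+O(b)}.$$
This tends to $\chi_-(F)$ as $b\to\infty$.\qed

\section{Quasi-Fuchsian subsurfaces of prescribed genus}\label{Sec-genus}

In this section we prove the results of the introduction, and then remove the assumption of independence. The group $H_2(M,L;\ZZ)$ is torsion-free, so it is a lattice in $H_2(M,L;\RR)$. Fix an auxiliary norm $|\cdot|$ on the latter.

\subsection{Building blocks}

\begin{lemma}\label{definite}
For any link $L$ there is a constant $C$ such that $|[F]|\leq C|\chi(F)|$ for every connected $\pi_1$-injective surface $F$ with $\chi(F)<0$ whose boundary covers components of $L$.
\end{lemma}

\begin{proof}
Make $F$ pleated, with geodesic boundary. Distinct boundary lines of its universal cover map to distinct geodesics, since otherwise two non-commuting elements would have commuting images. Distinct lifts of the geodesics of $L$ stay within distance one of each other only for a bounded time. Hence the boundary lines are a definite distance apart. So $\partial F$ has a collar of definite width, and its length is $O(|\chi(F)|)$. This bounds $\partial[F]$. By (F2) it also bounds the integrals of closed $2$-forms over $F$. These data determine $[F]$.
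\end{proof}

With Theorem \ref{extremal}, this gives $|\alpha|\leq C\|\alpha\|$ when $L$ is independent. Thus $\|\cdot\|$ extends to a norm on $H_2(M,L;\RR)$.

\begin{lemma}\label{blocks}
Let $L$ be independent and $\theta>0$. There are finitely many connected undistorted surfaces $Q_i$, with $\chi(Q_i)<0$, such that every $\alpha\in H_2(M,L;\QQ)$ can be written as
$$\alpha=\sum s_i[Q_i],\qquad s_i\geq0,\qquad\sum s_i|\chi(Q_i)|\leq(1+\theta)\|\alpha\|,$$
and the union of the $Q_i$ with $s_i>0$ is coherent. For empty $L$ one may take $\theta=0$.
\end{lemma}

\begin{proof}
The last sentence is Lemma \ref{closedBlocks}. In general, triangulate the boundary of a rational polytope about the origin by small rational simplices. Arrange that no coefficient of $\partial\alpha$ takes both signs on one simplex. For each vertex $v$, Theorem \ref{extremal} gives a surface that represents a multiple $nv$ and has $-\chi$ very close to $n\|v\|$. Let the $Q_i$ be the components of these surfaces. Write $\alpha=\sum t_vv$, with $t_v\geq0$, over the vertices of one simplex. If the simplices are small enough, $\sum t_v\|v\|$ exceeds $\|\alpha\|$ by an arbitrarily small proportion.
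\end{proof}

\subsection{Proof of Theorem \ref{main}}
Replace the blocks $Q_i$ by finite covers, so that each has positive genus and is either closed or has at least two boundary components. Choose a nonseparating simple closed curve $\gamma_i\subset Q_i$. Choose an epimorphism $\phi_i:\pi_1(Q_i)\to\ZZ$ that vanishes on $\gamma_i$ and on no boundary component. The resulting $n$-fold cyclic cover $Q_i(n)$ is connected, $\gamma_i$ lifts to it, and its number of boundary components is bounded independently of $n$.

Given an integral class $\alpha$, write $\alpha=\sum s_i[Q_i]$ as in Lemma \ref{blocks}. Add one closed block and its reverse, each with coefficient one. This changes the estimate by a constant. Put $n_i=\lfloor s_i\rfloor$, and let $\mathcal I$ be the set of indices with $n_i\geq1$, which is now nonempty. The remainder
$$\beta=\alpha-\sum n_i[Q_i]=\sum(s_i-n_i)[Q_i]$$
is integral and bounded. So only finitely many pairs $(\mathcal I,\beta)$ occur. Let $\ell_j$ be the components of $L$, and write $\partial\beta=\sum b_j[\ell_j]$. Each nonzero $b_j$ has the sign of the boundaries of the blocks used over $\ell_j$.

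Let $N$ be the disjoint union of the covers corresponding to $Q_i$, for $i\in\mathcal I$, and to $\ell_j^{b_j}$, for $b_j\neq0$. By (F5), we can draw two parallel, oppositely oriented copies of $\gamma_i$ at infinity in the cover of $Q_i$. Draw a longitude homotopic to $\ell_j^{b_j}$ in each solid torus. The union $c$ of all these curves is null-homologous in $M$. If there is no longitude, then $\Phi(c)=0$. Otherwise we arrange this by changing one longitude.

For a cap $Y$, the complex $\widehat N\cup Y$ is homotopy equivalent to
$$X=Y\cup\bigcup_{i\in\mathcal I}Q_i,$$
in which two boundary circles of $Y$ are attached to each $\gamma_i$. These circles cancel homologically, so $Y$ defines a class in $H_2(M,L;\ZZ)$ with boundary $\partial\beta$. By Theorem \ref{capping}(1), we can make this class equal to $\beta$ and give $Y$ any genus at least $g_0=g_0(\mathcal I,\beta)$.

Cut each $Q_i(n_i)$ along one lift of $\gamma_i$, and attach the two new boundary circles to the corresponding circles of $Y$. The result $F$ is connected and coherent, and it represents $\alpha$. Give $Y$ and the $Q_i$ hyperbolic metrics with geodesic boundary, in which the $\gamma_i$ are geodesic and the lengths match. Then $X$ is locally $\mathrm{CAT}(-1)$, and the natural map $F\to X$ is a locally isometric embedding. It is therefore $\pi_1$-injective with quasiconvex image. Since $X$ is undistorted in $M$, so is $F$. By Corollary \ref{closing}, $F$ is homotopic to a quasi-Fuchsian subsurface.

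The number of boundary components of $F$ is bounded, and
$$-\chi(F)=\sum n_i|\chi(Q_i)|+|\chi(Y)|.$$
When $Y$ has genus $g_0$, the genus of $F$ is at most $\frac12(1+\theta)\|\alpha\|+C$, with $C$ independent of $\alpha$. Raising the genus of $Y$ by one raises that of $F$ by one. This proves Theorem \ref{main}.\qed

\medskip
Corollary \ref{corClosed} is the case of empty $L$. For Corollary \ref{corScl}, recall that twice the stable commutator length of $\gamma$ is the infimum of $\|\alpha\|$ over the rational classes with $\partial\alpha=[\gamma]$ \cite[Proposition 2.10]{scl}. Apply Theorem \ref{main} to large multiples of such classes.

\subsection{Proof of Theorem \ref{sharp}}
By \cite{KM}, $\Gamma$ contains a closed quasi-Fuchsian surface group, of genus $h$ say. By Klein's combination theorem, $k$ suitable conjugates of it generate a convex cocompact free product. By (F4), this free product is a retract of $\pi_1(M')$ for a finite cover $M'$. So there are surfaces $S_1,\dots,S_k\to M'$ of genus $h$, and a map from $M'$ to the union of the $S_i$ joined by a tree, which is homotopic to the inclusion on each $S_i$. Put $\alpha=\sum[S_i]$. Then $\|\alpha\|\leq2k(h-1)$.

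Let $F$ be a connected closed surface representing $n\alpha$. Map it to the union above, and surger it along the preimages of generic points on the edges of the tree. This gives closed surfaces whose genera add up to at most $g(F)$. They map to the $S_i$, with total degree $n$ on each. By Kneser's inequality, a component of degree $d\neq0$ has genus at least $|d|(h-1)+1$. Hence
$$g(F)\geq k\big(n(h-1)+1\big)\geq\tfrac n2\|\alpha\|+k.$$
This proves Theorem \ref{sharp}.\qed

\subsection{Arbitrary links}
Suppose that $L$ consists of two pairs of parallel loops, from unrelated conjugacy classes, and that $\alpha$ is the sum of the two evident annuli. Then $\|\alpha\|=0$. By Lemma \ref{definite}, however, a connected $\pi_1$-injective representative of $n\alpha$ has $-\chi$ at least a constant times $n$. So Theorem \ref{main} fails for this link, and the norm must be modified.

For an arbitrary link $L$ and $\alpha\in H_2(M,L;\QQ)$, define
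$$\|\alpha\|_\vir=\inf\sum_i\|\alpha_i\|.$$
The infimum is over finite families of finite covers $M_i\to M$, independent links $L_i\subset M_i$ whose projections are homotoped into $L$, and classes $\alpha_i\in H_2(M_i,L_i;\QQ)$ whose images add up to $\alpha$. For independent $L$ this equals $\|\alpha\|$.

\begin{theorem}\label{allLinks}
For every link $L\subset M$, the function $\|\cdot\|_\vir$ is a norm. Every connected quasi-Fuchsian subsurface $(F,\partial F)\looparrowright(M,L)$ with $\chi(F)<0$ satisfies $-\chi(F)\geq\|[F]\|_\vir$. Theorem \ref{main} holds for $L$ with $\|\cdot\|_\vir$ in place of $\|\cdot\|$ and the word ``coherent'' omitted.
\end{theorem}

\begin{proof}
By (F4), such a surface $F$ lifts to a finite cover whose fundamental group retracts onto $\pi_1(F)$. Distinct boundary components have no conjugate nonzero powers in $\pi_1(F)$, hence none in that cover. So the lifted boundary is independent, and the lower bound follows. Together with \cite[Theorem 1.3]{LM}, whose surfaces are panted, this shows that $\|\cdot\|_\vir$ is finite. It is clearly a seminorm.

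Apply Theorem \ref{extremal} in the covers $M_i$, and project to $M$. This proves Theorem \ref{extremal} for $\|\cdot\|_\vir$, without coherence. By Lemma \ref{definite}, $\|\cdot\|_\vir$ is a norm. The proofs of Lemma \ref{blocks} and Theorem \ref{main} make no other use of independence, so they apply with the statements about coherence omitted.
\end{proof}

\section{Conclusions}\label{Sec-conclusions}

The least genus of a connected quasi-Fuchsian subsurface in a given class is now known up to a bounded error for closed classes, and up to a sublinear error for relative classes that are not represented by annuli. Two finer questions are not settled by our arguments.

\begin{question}
Can one take $\theta=0$ in Theorem \ref{main} when $L$ is not empty?
\end{question}

Our proof gives a positive answer whenever Lemma \ref{blocks} holds with $\theta=0$. In general it does not give a rate for the error.

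\begin{question}
Which classes in $H_2(M;\QQ)$ have a multiple whose norm is attained by a connected quasi-Fuchsian subsurface?
\end{question}

By Lemma \ref{closedBlocks}, the vertices of the Thurston unit ball have this property. By Theorem \ref{sharp}, not all classes do.

\end{document}
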